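\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\re}{Re}
\newcommand*{\Ptens}{\mathbin{\widehat\otimes}}
\newcommand*{\CC}{\mathbb C}
\newcommand*{\N}{\mathbb N}
\newcommand*{\FF}{\mathbb F}
\newcommand*{\EE}{\mathbb E}
\newcommand*{\cA}{\mathcal A}
\newcommand*{\cC}{\mathcal C}
\newcommand*{\cB}{\mathscr B}
\newcommand*{\cL}{\mathcal L}
\newcommand*{\cM}{\mathcal M}
\newcommand*{\cU}{\mathcal U}
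\newcommand*{\cV}{\mathcal V}
\newcommand*{\ev}{\mathrm{ev}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\la}{\langle}
\newcommand*{\ra}{\rangle}
\begin{document}
\title{Banach algebras of global dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite-dimensional simple Banach algebra which is quasi-free
and has the metric approximation property. Its global dimension and bidimension
are equal to one, which answers Helemskii's question of whether this value occurs
for semisimple Banach algebras. We also prove that no commutative Banach algebra
has global dimension one. Thus Helemskii's global dimension theorem holds for all
infinite-dimensional commutative Banach algebras, with no assumption on the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

An algebra is quasi-free \cite{Schelter,CQ} if its square-zero extensions split or,
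equivalently, if its homological bidimension is at most one. Such algebras abound in
pure algebra, and there are many of them among nonnormable Fr\'echet algebras.
For instance, Pirkovskii \cite{Pir} proved that the algebra with two generators $u,v$ and one
relation $uv=1$ has a whole family of quasi-free locally convex completions, including
the smooth Toeplitz algebra.

Banach algebras behave differently. According to Helemskii's global dimension theorem
\cite{X72,X1}, a commutative Banach algebra $A$ with infinite spectrum has global dimension
$\dg A\ge 2$, and hence bidimension $\db A\ge 2$. In particular, $1$ is a ``forbidden value''
for the dimensions of Banach function algebras. The same estimate was later obtained for
many separable $C^*$-algebras by Aristov \cite{Ar}, for weighted convolution algebras
by Ghahramani and Selivanov \cite{GS}, and for several other classes; see, e.g.,
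\cite{Sel93,Sel07}. The value $1$ is taken by the algebra of upper triangular
$2\times 2$ matrices, but this algebra is neither semisimple nor commutative.
This leads to two questions, which go back to Helemskii
(see \cite{X1,X31,X_HOA} for the problem of forbidden values).
Can a semisimple Banach algebra have global dimension one? Can a commutative one?
As far as we know, both questions have remained open.

In this paper we answer them. The answer to the first question is yes:
{\em there is a simple, separable, amenable Banach algebra $\cA$ with the metric approximation
property such that $\dg\cA=\db\cA=1$} (Theorem~\ref{thm:simple}). The approximation property is
significant here. It is the standard hypothesis in structure theorems of topological
homology, and in its presence $\dg A=0$ forces $A$ to be finite-dimensional \cite[Chap.~IV]{X1}.
The answer to the second question is no: {\em a commutative Banach algebra with $\dg A\le 1$
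is isomorphic to $\CC^n$} (Theorem~\ref{thm:comm}). The new case is that of radical
algebras, but our proof treats all commutative algebras at once and does not use
Helemskii's theorem.

The algebra $\cA$ is a completion of the analog of the algebraic Toeplitz algebra with infinitely
many generators, i.e., of the algebraic version $\cC$ of the Cuntz algebra $\mathcal O_\infty$
\cite{Cuntz}. Other Banach completions of such algebras were studied, e.g., in \cite{DLR,NCP}.
The method of \cite{Pir}, which rests on homological epimorphisms, is not available here
(see Remark~\ref{rem:epi}). Instead, we design the norm in such a way that a specific sequence of
tensors becomes an approximate diagonal, and an associated sum, modeled on a martingale
paraproduct, stays bounded. To make a tensor small we write it as an average of elementary tensors
built from almost orthogonal vectors. This idea comes from the examples of Enflo \cite{Enflo} and
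Davie \cite{Davie} of spaces without the approximation property. In our case the approximation
property survives, and we prove this by using length multipliers, as Haagerup
\cite{Haagerup} did for free groups. In the commutative case we follow Helemskii in testing
the dimension on a module of bounded families and in exploiting the projectivity of a maximal
ideal. A weak compactness argument replaces his use of points of the spectrum.

\section{Preliminaries}
\subsection{Banach algebras and modules}
We refer to \cite{X1} for the facts collected in this subsection.
Algebras are complex, associative and unital, and modules are unital.
In a Banach algebra we assume that $\|1\|=1$. The symbol $\Ptens$ denotes the projective
tensor product, and $\cB(X,Y)$ is the space of bounded operators from $X$ to $Y$.

Let $A$ be a Banach algebra. A left Banach $A$-module $X$ is {\em projective} if
the action $A\Ptens X\to X$ has a right inverse which is a bounded $A$-module morphism.
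The {\em global dimension} $\dg A$ is the least $n\le\infty$ such that each left Banach $A$-module
has a projective resolution of length at most $n$ which splits as a complex of Banach spaces.
The {\em bidimension} $\db A$ is the least length of such a resolution of $A$ by projective
bimodules. We have $\dg A\le\db A$, and $\db A\le 1$ if and only if the continuous Hochschild
cohomology groups $H^n(A,M)$ vanish for all $n\ge 2$ and all Banach $A$-bimodules $M$.
In this case $A$ is called {\em quasi-free}.
If $\dg A\le 1$, then each closed left ideal of finite codimension is projective, and
\begin{equation}
\label{H2}
H^2(A,\cB(X,Y))\cong\Ext^2_A(X,Y)=0
\end{equation}
for all left Banach $A$-modules $X,Y$.

Let $\mu\colon A\Ptens A\to A$ be the multiplication, and let $\Omega^1A=\Ker\mu$.
This is a direct summand of $A\Ptens A$ as a right module. Each bounded derivation from $A$ to
a Banach bimodule is the composition of the derivation
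\[
d\colon A\to\Omega^1A,\qquad da=1\otimes a-a\otimes 1,
\]
with a unique bounded bimodule morphism. The algebra $A$ is quasi-free if and only if
the bimodule $\Omega^1A$ is projective (see also \cite{CQ,Pir}).

For an element $x$ of a bimodule we write $[a,x]=ax-xa$. If there is a bounded sequence
$(\Delta_n)$ in $A\Ptens A$ such that $\mu(\Delta_n)=1$ and $[a,\Delta_n]\to 0$ for all $a\in A$,
then $A$ is amenable \cite{Johnson}.

A Banach space $E$ has the {\em metric approximation property} if its identity map is a
pointwise limit of a net of finite rank contractions. In this case, for each Banach space $X$, the
maps $1\otimes f\colon E\Ptens X\to E$ $(f\in X^*)$ separate the points of $E\Ptens X$.

\subsection{The algebraic Cuntz algebra}
Let $\FF_q$ be the field with $q$ elements. Put $I_n=\FF_3^n$, and let $I$ be the disjoint
union of the sets $I_n$ $(n\ge 1)$. We denote by $\cC$ the algebra generated by the
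{\em letters} $u_i,v_i$ $(i\in I)$ subject to the relations
\[
u_iv_j=\delta_{ij}1\qquad (i,j\in I).
\]
For $i\in I_n$, the letters $u_i$ and $v_i$ are said to have {\em level} $n$.
The subalgebra generated by the letters of level at most $b$ is denoted by $\cC_b$.
It is well known that the {\em monomials}
\begin{equation}
\label{monomial}
\gamma=v_{i_1}\cdots v_{i_p}u_{j_q}\cdots u_{j_1}\qquad (p,q\ge 0)
\end{equation}
form a basis of $\cC$. Let $\gamma^*$ be the corresponding coordinate functionals, and let
$\omega=1^*$. The functional $\omega$ vanishes on the right ideal $\cV=\sum_i v_i\cC$ and on
the left ideal $\cU=\sum_i\cC u_i$.

All coordinates can be recovered from $\omega$. Indeed, for $\gamma$ as in \eqref{monomial}, put
\[
\omega_\gamma(x)=\omega(u_{i_p}\cdots u_{i_1}\,x\,v_{j_1}\cdots v_{j_q}).
\]
Then $\omega_\gamma$ equals $1$ on $\gamma$ and on the monomials obtained from $\gamma$ by
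successively deleting middle pairs of the form $v_iu_i$, and it vanishes on the other monomials. Hence
\begin{equation}
\label{coord}
\gamma^*=
\begin{cases}
\omega_\gamma-\omega_{\gamma'} & \text{if $p,q\ge 1$ and $i_p=j_q$},\\
\omega_\gamma & \text{otherwise},
\end{cases}
\end{equation}
where $\gamma'$ is $\gamma$ with the pair $v_{i_p}u_{j_q}$ deleted.

Let $H$ be the space of finitely supported functions on $I$, with the standard basis $(e_i)$ and
the inner product $\la\xi,\eta\ra=\sum_i\bar\xi_i\eta_i$. Let $H_n$ be the span of
$\{e_i:i\in I_n\}$, and let $p_b$ be the orthogonal projection onto $H_1\oplus\dots\oplus H_b$.
Given $\xi\in H$ and an operator $y=(y_{ij})$ on $H$ with finitely many nonzero entries, put
\[
v(\xi)=\sum_i\xi_iv_i,\qquad u(\xi)=\sum_i\bar\xi_iu_i,\qquad m(y)=\sum_{i,j}y_{ij}v_iu_j.
\]
The defining relations give
\begin{equation}
\label{rules}
\begin{aligned}
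u(\varphi)v(\xi)&=\la\varphi,\xi\ra 1, &\qquad u(\varphi)m(y)&=u(y^*\varphi),\\
m(y)v(\xi)&=v(y\xi), & m(y)m(y')&=m(yy').
\end{aligned}
\end{equation}

\section{A Banach completion of the Cuntz algebra}
\label{sect:norm}

In this section we define the algebra $\cA$ by declaring certain elements of $\cC$ to be
contractions. We need two families of vectors in $H$.

The first family is attached to the branches of the ternary tree. Let $\zeta=e^{2\pi i/3}$.
For $c=(c_1,c_2,\dots)\in\FF_3^\N$, put
\[
h_k(c)=\zeta^{c_{k+1}}e_{(c_1,\dots,c_k)}\in H_k,\qquad s_b(c)=h_1(c)+\dots+h_b(c).
\]
The second family consists of the mutually unbiased bases of \cite{WF}. For each $n$, fix a bijection
between $I_n$ and $\FF_{3^n}$ and a nontrivial additive character $\chi$ of $\FF_{3^n}$, and put
\[
f^n_{\alpha,\beta}=3^{-n/2}\sum_{x\in\FF_{3^n}}\chi(\alpha x^2+\beta x)\,e_x\in H_n
\qquad(\alpha,\beta\in\FF_{3^n}).
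\]
For a fixed $\alpha$ these vectors form an orthonormal basis of $H_n$. The standard evaluation of
the modulus of a quadratic Gauss sum gives
\begin{equation}
\label{unbiased}
|\la f^n_{\alpha,\beta},f^n_{\alpha',\beta'}\ra|=|\la f^n_{\alpha,\beta},e_i\ra|=3^{-n/2}
\qquad(\alpha\ne\alpha',\ i\in I_n).
\end{equation}

Let $B_0\subset H$ be the absolutely convex hull of all the vectors $s_b(c)$ and $f^n_{0,\beta}$.
Let $B_1$ be the absolutely convex hull of $B_0$ and of all the vectors
$3^{n/4}f^n_{\alpha,\beta}$ with $\alpha\ne 0$. For $B\subset H$, put
$B^\circ=\{\varphi\in H:|\la\varphi,\xi\ra|\le 1\text{ for all }\xi\in B\}$.
Finally, let $\cM$ be the set of all operators $y$ on $H$ which have finitely many nonzero entries and
satisfy $y(B_1)\subset B_0$. The definitions and \eqref{unbiased} imply that
\begin{gather}
\label{memb}
\tfrac12e_i\in B_0,\qquad e_i\in B_1^\circ,\qquad
3^{n/4}f^n_{\alpha,\beta}\in B_1\cap B_0^\circ\quad(\alpha\ne 0),\\
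\label{incl}
B_0\subset B_1,\qquad B_1^\circ\subset B_0^\circ,\qquad \cM\cM\subset\cM,\qquad
y^*(B_0^\circ)\subset B_1^\circ\quad(y\in\cM).
\end{gather}
Moreover, each $p_k$ maps $B_0$ and $B_1$ into themselves, whence
\begin{equation}
\label{trunc}
p_kB_0\subset B_0,\qquad p_kB_1^\circ\subset B_1^\circ,\qquad
p_k\cM\subset\cM,\qquad\cM p_k\subset\cM.
\end{equation}

For $n\ge 4$, let $\cL_n$ consist of the elements $u_i$ and $v_i/2$ with
$i\in I_1\cup\dots\cup I_{n-3}$. Since $2|\cL_n|=2(3^{n-2}-3)<3^{n-1}-1$, we can choose elements
\[
\alpha_n(a,\sigma)\in\FF_{3^n}\setminus\FF_3\qquad(a\in\cL_n,\ \sigma=\pm1)
\]
lying in pairwise different cosets of $\FF_3$. Then all the elements $\alpha_n(a,\sigma)$ and
$\alpha_n(a,\sigma)+1$ are distinct and nonzero. Given $n\ge4$, $a\in\cL_n$, $\sigma=\pm1$ and
$\beta\in\FF_{3^n}$, write $\alpha=\alpha_n(a,\sigma)$ and put
\begin{equation}
\label{ST}
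\begin{aligned}
\eta&=3^{n/4}f^n_{\alpha,\beta}, &\qquad \eta'&=\sigma\,3^{n/4}f^n_{\alpha+1,\beta},\\
S^n_{a,\sigma,\beta}&=\tfrac12\bigl(v(\eta)-v(\eta')a\bigr), &
T^n_{a,\sigma,\beta}&=\tfrac12\bigl(a\,u(\eta)+u(\eta')\bigr).
\end{aligned}
\end{equation}
We call $n$ the level of these two elements.

\begin{definition}
A {\em generator} is an element of $\cC$ of one of the following five types:
\begin{gather*}
\text{(V) } v(\xi),\ \xi\in B_0;\qquad
\text{(U) } u(\varphi),\ \varphi\in B_1^\circ;\qquad
\text{(M) } m(y),\ y\in\cM;\\
\text{(S) } S^n_{a,\sigma,\beta};\qquad
\text{(T) } T^n_{a,\sigma,\beta}.
\end{gather*}
Generators of types V, U, M have {\em size} $1$, and those of types S, T have size $2$.
Generators of types V, S are called {\em left}, and those of types U, T are called {\em right}.
A {\em word} is a formal product of generators, the empty word being $1$. Its size is the sum of the
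sizes of its factors. It is a word {\em over $\cC_b$} if all its factors lie in $\cC_b$.
A word is {\em reduced} if no factor of type U, M, or T is immediately followed by a factor of
type V, M, or S.
\end{definition}

Thus a reduced word consists of some left generators, followed by at most one generator of type M,
followed by some right generators. Left generators lie in $\cV$, right generators lie in $\cU$,
and generators of type M lie in $\cV\cap\cU$. By \eqref{memb}, the elements $u_i$ and $v_i/2$
are generators of size $1$.

We use the same notation for a word and for its value in $\cC$. Let $K_{b,L}\subset\cC_b$ be the
absolutely convex hull of the words over $\cC_b$ of size at most $L$.

\begin{lemma}
\label{lemma:reduce}
$K_{b,L}$ is the absolutely convex hull of the reduced words over $\cC_b$ of size at most $L$.
\end{lemma}
\begin{proof}
By induction on the size, it suffices to express each of the nine kinds of nonreduced products of two
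generators as an absolutely convex combination of words of smaller size, without leaving $\cC_b$.
Four cases follow from \eqref{rules} and \eqref{incl}. Next, let $S,T$ be as in \eqref{ST}, and let
$\xi\in B_0$, $\varphi\in B_1^\circ$, $y\in\cM$. Then
\begin{align*}
u(\varphi)S&=\tfrac12\bigl(\la\varphi,\eta\ra1-\la\varphi,\eta'\ra a\bigr), &
m(y)S&=\tfrac12\bigl(v(y\eta)-v(y\eta')a\bigr),\\
Tv(\xi)&=\tfrac12\bigl(\la\eta,\xi\ra a+\la\eta',\xi\ra1\bigr), &
Tm(y)&=\tfrac12\bigl(a\,u(y^*\eta)+u(y^*\eta')\bigr).
\end{align*}
Since $\eta,\eta'\in B_1\cap B_0^\circ$, each of these words of size $3$ is an absolutely convex
combination of words of size at most $2$.

Finally, let $\tilde S=\frac12(v(\tilde\eta)-v(\tilde\eta')\tilde a)$ be any generator of type S. We have
\[
T\tilde S=\tfrac14\bigl(\la\eta,\tilde\eta\ra a-\la\eta',\tilde\eta'\ra\tilde a
+\la\eta',\tilde\eta\ra1-\la\eta,\tilde\eta'\ra a\tilde a\bigr).
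\]
If the levels of $T$ and $\tilde S$ differ, this is zero. Suppose that they coincide. By \eqref{unbiased}
and the choice of $\alpha_n$, the last two inner products have modulus $1$. If $T$ and $\tilde S$ have the
same parameters $(a,\sigma,\beta)$, then the first two terms cancel. Otherwise the first two inner
products have modulus $0$ or $1$. In all cases $T\tilde S$ is an absolutely convex combination of
words of size at most $2$.
\end{proof}

For $x\in\cC$, we now put
\[
\|x\|=\inf\Bigl\{\sum_k|c_k| : x=\sum_kc_kw_k\Bigr\},
\]
where the infimum is taken over all representations of $x$ as a finite linear combination of words.

\begin{prop}
\label{prop:norm}
The function $\|\cdot\|$ is a submultiplicative norm on $\cC$, and $\|1\|=\|\omega\|=1$. For each
monomial $\gamma$ with $\ell$ letters we have
\begin{equation}
\label{coord_est}
\|\gamma\|\,\|\gamma^*\|\le 2^{\ell+1}.
\end{equation}
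\end{prop}
\begin{proof}
The words span $\cC$ and are closed under multiplication, so $\|\cdot\|$ is a submultiplicative
seminorm with $\|1\|\le1$. A nonempty reduced word lies in $\cV$ or in $\cU$, and is therefore
annihilated by $\omega$. By Lemma~\ref{lemma:reduce}, $|\omega(w)|\le1$ for every word $w$.
Hence $|\omega(x)|\le\|x\|$ for all $x$, and $\|1\|=1$. Since $\|u_i\|\le1$ and $\|v_i\|\le2$,
for $\gamma$ as in \eqref{monomial} we have $\|\gamma\|\le2^p$, and \eqref{coord} gives
$|\gamma^*(x)|\le2^{q+1}\|x\|$. This proves \eqref{coord_est} and shows that $\|\cdot\|$ is a norm.
\end{proof}

\begin{definition}
The Banach algebra $\cA$ is the completion of $(\cC,\|\cdot\|)$.
\end{definition}

Clearly, $\cA$ is separable and infinite-dimensional.

\section{The approximation property}
\label{sect:AP}

We approximate the identity map of $\cA$ in two steps. First we discard the letters of high
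level, and then we damp long monomials. Let $P_b\colon\cC\to\cC_b$ be the linear projection which
annihilates every monomial containing a letter of level greater than $b$.

\begin{lemma}
\label{lemma:Pb}
If $x\in\cC$ and $\|x\|<1$, then $P_bx\in K_{b,L}$ for some $L$.
\end{lemma}
\begin{proof}
Checking on monomials, we see that $P_b$ is a $\cC_b$-bimodule map, and that
$P_b(v_iz)=P_b(zu_i)=0$ for all $z\in\cC$ if the level of $v_i$ exceeds $b$. It follows that
$P_b(gz)=P_b(g)P_b(z)$ for each left generator $g$, and $P_b(zg)=P_b(z)P_b(g)$ for each right
generator $g$. Hence $P_b(g_1\cdots g_r)=P_b(g_1)\cdots P_b(g_r)$ for each reduced word.
The map $P_b$ fixes or annihilates each generator of type S or T, and it takes
$v(\xi)$, $u(\varphi)$, $m(y)$ to $v(p_b\xi)$, $u(p_b\varphi)$, $m(p_byp_b)$.
By \eqref{trunc}, the image of a reduced word is therefore zero or a word over $\cC_b$.
It remains to apply Lemma~\ref{lemma:reduce}.
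\end{proof}

Define weights by
\[
\nu_1=1,\qquad\nu_n=16\cdot9^n\,\nu_{n-1}\quad(n\ge2).
\]
A letter of level $n$ is given the weight $\nu_n$, and the weight $\nu(\gamma)$ of a monomial is the
sum of the weights of its letters. Let $N\colon\cC\to\cC$ be the linear map such that
$N\gamma=\nu(\gamma)\gamma$. We will compare $N$ with the derivation $\partial$ of $\cC$ given by
\[
\partial v_i=\nu_nv_i,\qquad\partial u_i=-\nu_nu_i\qquad(i\in I_n).
\]
For a generator $g$ we have
\begin{align}
\label{Nleft}
N(gx)&=\partial(g)x+gN(x) &&\text{if $g$ is of type V, or of type S and $x\in\cV$};\\
\label{Nright}
N(xg)&=N(x)g-x\,\partial(g) &&\text{if $g$ is of type U, or of type T and $x\in\cU$}.
\end{align}
Indeed, the identity in \eqref{Nleft} holds for $g=v_i$ and every monomial $x$. It also holds for
$g=u_i$ and every monomial $x$ which begins with some $v_j$. Applying these two cases in turn,
we obtain it for $g=v_ia$, where $a$ is a letter and $x\in\cV$. This gives \eqref{Nleft},
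and \eqref{Nright} is its mirror image.

Fix $b$, and put $\kappa=1-(2\nu_b)^{-1}$, so that $1/2\le\kappa<1$ and $\kappa\nu_b\ge\nu_b-1$.
Given $x\in\cC$ and a word $w$ over $\cC_b$ of size $L$, we write $x\sim w$ if
\[
x-\lambda w\in\kappa\lambda K_{b,L}\quad\text{for some }\lambda\in[0,2\nu_bL].
\]
Since $K_{b,L}K_{b,L'}\subset K_{b,L+L'}$, we have
\begin{equation}
\label{Leibniz}
x\sim w,\quad x'\sim w'\quad\Longrightarrow\quad xw'+wx'\sim ww'.
\end{equation}

\begin{lemma}
\label{lemma:N}
For each reduced word $w$ over $\cC_b$ we have $Nw\sim w$.
\end{lemma}
\begin{proof}
For the empty word, take $\lambda=0$. We next show that, for generators $g\in\cC_b$,
\begin{equation}
\label{gen}
Ng\sim g,\qquad\partial g\sim g\ \text{ if $g$ is left},\qquad-\partial g\sim g\ \text{ if $g$ is right}.
\end{equation}
Let $\nu$ denote the operator on $H$ which multiplies $H_n$ by $\nu_n$. On $p_bH$ we have
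\[
\nu=\nu_b1-\sum_{k=1}^{b-1}(\nu_{k+1}-\nu_k)p_k.
\]
The coefficients in this sum are positive and add up to $\nu_b-1$. Also,
\begin{gather*}
Nv(\xi)=\partial v(\xi)=v(\nu\xi),\qquad Nu(\varphi)=-\partial u(\varphi)=u(\nu\varphi),\\
Nm(y)=m(\nu y+y\nu).
\end{gather*}
Together with \eqref{trunc}, this gives \eqref{gen} for the types V and U (with $\lambda=\nu_b$)
and for the type M (with $\lambda=2\nu_b$).

Now let $S,T$ be as in \eqref{ST}, with $n\le b$. The vectors $\eta,\eta'$ have $\ell^1$-norm
$3^{3n/4}$, whence
\begin{equation}
\label{crude}
\tfrac12v(\eta),\ \tfrac12v(\eta'),\ \tfrac12u(\eta),\ \tfrac12u(\eta')\in3^nK_{b,1}.
\end{equation}
The elements $NS-\nu_nS$ and $\partial S-\nu_nS$ are multiples of $\frac12v(\eta')a$, and the
elements $NT-\nu_nT$ and $-\partial T-\nu_nT$ are multiples of $\frac12a\,u(\eta)$. In each case the
coefficient has modulus at most $\nu_{n-1}$. So all four lie in
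$3^n\nu_{n-1}K_{b,2}\subset\kappa\nu_nK_{b,2}$. This proves \eqref{gen}.

Consider next a word $w=gg'$, where $g$ is left and $g'$ is right. If $g$ is of type V or $g'$ is of type U,
then $Nw\sim w$ by \eqref{Nleft}--\eqref{gen}. Suppose that $g$ and $g'$ are of types S and T, with levels $n,n'$
and parameters $a\in\cL_n$, $a'\in\cL_{n'}$. Put $k=\max\{n,n'\}$. Then $w$ is a sum of four terms
$\pm\frac12v(\xi)\,x\,\frac12u(\varphi)$, where $\xi\in H_n$ and $\varphi\in H_{n'}$ are vectors as in
\eqref{crude}, and $x\in\{1,a,a',aa'\}$. Each such $x$ is a scalar multiple of a monomial of weight at most
$2\nu_{k-1}$. The operator $N$ multiplies the corresponding term by this weight plus $\nu_n+\nu_{n'}$. Therefore
\[
Nw-(\nu_n+\nu_{n'})w\in8\cdot9^k\nu_{k-1}K_{b,4}=\tfrac12\nu_kK_{b,4},
\]
and again $Nw\sim w$.

Any other reduced word $w$ with at least two factors has one of the following two forms, with $x$
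reduced. Either $w=gx$, where $g$ is left and $x$ begins with a factor of type V, S, or M;
or $w=xg$, where $g$ is right and $x$ ends with a factor of type U, T, or M.
We have $x\in\cV$ in the first case and $x\in\cU$ in the second. Thus the result follows from
\eqref{Nleft}--\eqref{gen} by induction on the number of factors.
\end{proof}

\begin{theorem}
\label{thm:MAP}
The algebra $\cA$ has the metric approximation property, and the functionals $\gamma^*$ separate the
points of $\cA$.
\end{theorem}
\begin{proof}
Fix $b$ and $\kappa$ as above, and consider the open sector
\[
\Sigma=\bigl\{z\in\CC:\re z>\tfrac12(1+\kappa)|z|\bigr\}\supset(0,+\infty).
\]
If $\theta\in\Sigma\cup\{0\}$ and $|\theta|\le1-\kappa$, then
\[
|1-\theta|+\kappa|\theta|\le1-\re\theta+\tfrac12|\theta|^2+\kappa|\theta|\le1.
\]
Take $h\in\Sigma$ with $2\nu_bL|h|\le1-\kappa$, and let $w$ be a reduced word over $\cC_b$ of size
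at most $L$. By Lemma~\ref{lemma:N}, for some $\lambda\in[0,2\nu_bL]$ we have
\[
(1-hN)w\in\bigl(|1-h\lambda|+\kappa|h\lambda|\bigr)K_{b,L}\subset K_{b,L}.
\]
By Lemma~\ref{lemma:reduce}, $1-hN$ maps $K_{b,L}$ into itself. Hence, for $z\in\Sigma$ and $x\in K_{b,L}$,
we have $\|(1-zN/k)^kx\|\le1$ for all sufficiently large $k$. Since $x$ is a finite combination of
eigenvectors of $N$, we may let $k\to\infty$ and obtain $\|e^{-zN}x\|\le1$.
By Lemma~\ref{lemma:Pb}, the map $e^{-zN}P_b$ therefore extends to a contraction
\[
\Phi_{b,z}\colon\cA\to\cA\qquad(z\in\Sigma).
\]

The function $z\mapsto\Phi_{b,z}$ is bounded, and $z\mapsto\Phi_{b,z}x$ is holomorphic for each $x$ in the
dense subspace $\cC$. So it is holomorphic on $\Sigma$ for the operator norm.
The number of monomials in $\cC_b$ with $\ell$ letters grows at most exponentially in $\ell$, and
each of them has weight at least $\ell$. By \eqref{coord_est}, for all sufficiently large real $t$,
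\begin{equation}
\label{nuclear}
\Phi_{b,t}=\sum_{\gamma\in\cC_b}e^{-t\nu(\gamma)}\gamma^*(\,\cdot\,)\,\gamma,
\end{equation}
where the series converges absolutely in the operator norm. For such $t$, the operator $\Phi_{b,t}$ lies in the norm
closure $\mathscr F$ of the finite rank operators. Applying the identity theorem in
$\cB(\cA,\cA)/\mathscr F$, we conclude that $\Phi_{b,z}\in\mathscr F$ for all $z\in\Sigma$.

As $b\to\infty$, the contractions $\Phi_{b,1/b}\in\mathscr F$ converge to the identity on each monomial, and
hence pointwise on $\cA$. This gives the metric approximation property. Finally, suppose that $x\in\cA$ and
$\gamma^*(x)=0$ for all $\gamma$. By \eqref{nuclear} and the identity theorem, $\Phi_{b,t}x=0$ for all
$b$ and all $t>0$. Hence $x=\lim_b\Phi_{b,1/b}x=0$.
\end{proof}

\begin{corollary}
\label{cor:simple}
For each nonzero $x\in\cA$ there exist $y,z\in\cA$ such that $yxz=1$. In particular, $\cA$ is simple.
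\end{corollary}
\begin{proof}
By Theorem~\ref{thm:MAP} and \eqref{coord}, there are $y,z\in\cC$ with $\omega(yxz)=1$.
Choose $i_n\in I_n$ for each $n$. The operators $w\mapsto u_{i_n}wv_{i_n}$ on $\cA$ have norm at most $2$.
They fix $1$, and they annihilate any other given monomial when $n$ is large. So they converge pointwise to
$\omega(\cdot)1$. Thus $u_{i_n}yxzv_{i_n}$ is invertible for large $n$, and the result follows.
\end{proof}

\section{Approximate diagonals and quasi-freeness}
\label{sect:diag}

We now give a sufficient condition for quasi-freeness in terms of approximate diagonals and check it
for $\cA$. For a Banach algebra $A$, define a contractive bilinear map
\[
(A\Ptens A)\times(A\Ptens A)\to A\Ptens A\Ptens A,\qquad
(x\otimes y)*(x'\otimes y')=x\otimes yx'\otimes y'.
\]
We regard $A\Ptens A\Ptens A$ as a bimodule with respect to the outer factors. Then
\begin{equation}
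\label{star}
[a,\Delta*\Delta']=[a,\Delta]*\Delta'+\Delta*[a,\Delta']\qquad(a\in A).
\end{equation}

\begin{prop}
\label{prop:crit}
Let $A$ be a Banach algebra, and let $(\Delta_n)_{n\ge0}$ be a bounded sequence in $A\Ptens A$ such that
$\Delta_0=1\otimes1$ and $\mu(\Delta_n)=1$ for all $n$. Suppose that
\begin{enumerate}
\item[\upshape(i)] $\sum_n\|[a,\Delta_n]\|<\infty$ for all $a$ in a set which generates a dense subalgebra of $A$;
\item[\upshape(ii)] the sequence $\tau_n=\sum_{k=0}^{n-1}\Delta_k*(\Delta_k-\Delta_{k+1})$ is bounded.
\end{enumerate}
Then $A$ is amenable and quasi-free.
\end{prop}
\begin{proof}
The elements $a$ for which the series in (i) converges form a dense subalgebra $A_0$.
Since $(\Delta_n)$ is bounded, $[a,\Delta_n]\to0$ for all $a\in A$, and so $A$ is amenable.

We have $\Delta_k-\Delta_{k+1}\in\Omega^1A$, so each $\tau_n$ belongs to $Q=A\Ptens\Omega^1A$.
The bimodule $Q$ is a direct summand of the free bimodule $A\Ptens A\Ptens A$, and is therefore projective.
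By \eqref{star}, the sequence $[a,\tau_n]$ converges for each $a\in A_0$. By (ii), it converges for each
$a\in A$, and
\[
D\colon A\to Q,\qquad D(a)=-\lim_n[a,\tau_n],
\]
is a bounded derivation. Write $D=\rho d$, where $\rho\colon\Omega^1A\to Q$ is a bounded bimodule morphism.
The left action $\pi\colon Q\to\Omega^1A$ is a bimodule morphism too, and
\[
\pi(\tau_n)=\sum_{k=0}^{n-1}\mu(\Delta_k)(\Delta_k-\Delta_{k+1})=1\otimes1-\Delta_n.
\]
Hence $\pi D=d$, and so $\pi\rho$ is the identity map. Thus $\Omega^1A$ is a retract of $Q$ and is projective.
\end{proof}

Returning to $\cA$, we put $\Delta_0=1\otimes1$ and
\[
\Delta_n=3^{-n}\sum_{i\in I_n}u_i\otimes v_i\qquad(n\ge1).
\]
Clearly, $\mu(\Delta_n)=1$ and $\|\Delta_n\|\le2$. Observe that $\Delta_n$ is also the average of
$u(\xi)\otimes v(\xi)$ over any orthonormal basis of $H_n$. Below, $\EE$ denotes the average with respect
to the uniform distribution of the parameters.

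\begin{lemma}
\label{lemma:comm}
If $n\ge4$ and $a\in\cL_n$, then $\|[a,\Delta_n]\|\le4\cdot3^{-n/2}$.
\end{lemma}
\begin{proof}
We use the notation \eqref{ST} and average over $\sigma$ and $\beta$. By the above observation,
\[
\EE\,u(\eta)\otimes v(\eta)=\EE\,u(\eta')\otimes v(\eta')=3^{n/2}\Delta_n.
\]
By the orthogonality of characters, the average of $u(f^n_{\alpha,\beta})\otimes v(f^n_{\alpha',\beta})$
over $\beta$ equals
\[
3^{-n}\sum_{x\in\FF_{3^n}}\chi\bigl((\alpha'-\alpha)x^2\bigr)\,u_x\otimes v_x,
\]
which depends only on $\alpha'-\alpha$. So the contributions of $\sigma=1$ and $\sigma=-1$ to the mixed
terms cancel, i.e.,
\[
\EE\,u(\eta)\otimes v(\eta')=\EE\,u(\eta')\otimes v(\eta)=0.
\]
It follows that
\[
\EE\,T^n_{a,\sigma,\beta}\otimes S^n_{a,\sigma,\beta}=\tfrac14\,3^{n/2}(a\Delta_n-\Delta_na).
\]
The left-hand side has norm at most $1$, because all generators are contractions.
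\end{proof}

\begin{lemma}
\label{lemma:para}
For each $n\ge2$ we have $\bigl\|\sum_{k=1}^{n-1}\Delta_k*(\Delta_k-\Delta_{k+1})\bigr\|\le6$.
\end{lemma}
\begin{proof}
Let $c_k\in\FF_3$, $\eps_k\in\{\pm1\}$ and $\beta_k\in\FF_{3^k}$ $(k\ge1)$ be independent and uniformly
distributed; only finitely many of them will be used. Write $h_k=h_k(c)$ and
$g_k=\eps_kf^k_{0,\beta_k}\in B_0$. We have
\begin{equation}
\label{cov}
\EE\,u(g_k)\otimes v(g_l)=\EE\,u(h_k)\otimes v(h_l)=\delta_{kl}\Delta_k.
\end{equation}
For $k=l$ this is clear. For $k\ne l$, average first over $\eps_k$ in the first expression, and over
$c_{j+1}$ with $j=\max\{k,l\}$ in the second one. Define $\varphi\in H$ and an operator $y$ on $H$ by
\[
\varphi=\sum_{k=1}^{n-1}g_k,\qquad y\xi=\sum_{k=1}^{n-1}\la h_k-h_{k+1},\xi\ra\,g_k.
\]
Then $m(y)=\sum_kv(g_k)u(h_k-h_{k+1})$, and so
\[
u(\varphi)\otimes m(y)\otimes v(s_n(c))
=\sum_{k,l=1}^{n-1}\bigl(u(g_l)\otimes v(g_k)\bigr)*\bigl(u(h_k-h_{k+1})\otimes v(s_n(c))\bigr).
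\]
By independence and \eqref{cov}, the average of this tensor is the sum in the statement.
Since $s_n(c)\in B_0$, it remains to show that $\varphi\in2B_1^\circ$ and $y\in3\cM$.

Let $\xi$ be one of the vectors whose absolutely convex hull is $B_1$, and put $t_k=\la h_k,\xi\ra$.
It suffices to check that
\begin{equation}
\label{two}
|\la\varphi,\xi\ra|\le2,\qquad\sum_k|t_k-t_{k+1}|\le3.
\end{equation}
If $\xi=s_b(c')$, then $|\la\varphi,\xi\ra|\le\sum_{k\ge1}3^{-k/2}<2$ by \eqref{unbiased}.
In this case $(t_k)$ has the form $(1,\dots,1,\theta,0,0,\dots)$ with $|\theta|\le1$, where the initial
string of ones may be empty. So its variation is at most $3$.
If $\xi=f^j_{0,\beta}$, or if $\xi=3^{j/4}f^j_{\alpha,\beta}$ with $\alpha\ne0$, then \eqref{unbiased} gives
$|\la\varphi,\xi\ra|\le1$ and $|t_j|\le1$, while $t_k=0$ for $k\ne j$. Thus \eqref{two} holds in all cases.
\end{proof}

\section{Maximal ideals of commutative algebras}
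\label{sect:comm}

This section is independent of Sections~\ref{sect:norm}--\ref{sect:diag}. Its goal is the following result.

\begin{theorem}
\label{thm:ideal}
Let $A$ be a commutative Banach algebra with $\dg A\le1$, and let $R$ be a maximal ideal of $A$. Then there is
no net $(z_\lambda)$ of unit vectors in $R$ such that $az_\lambda\to0$ for all $a\in R$.
\end{theorem}

We need two lemmas. Phillips's lemma \cite{RSP} implies that the diagonal entries of a bounded operator from
$\ell^\infty$ to $c_0$ tend to zero. Since $A$ need not be separable, we need a substitute for this fact
which works for nets. We obtain it by a free set argument of Kuratowski--Sierpi\'nski type.

Let $\Lambda$ be a directed set, and let $t\mapsto\lambda(t)$ be a map from a set $\Gamma$ to $\Lambda$.
Denote by $Z$ the closed subspace of all $\xi\in\ell^\infty(\Gamma)$ with the following property: for each
$\eps>0$ there is $\lambda\in\Lambda$ such that $|\xi_t|<\eps$ whenever $\lambda(t)\ge\lambda$.
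We write $1_E$ for the indicator function of $E\subset\Gamma$, and $1_t$ for $1_{\{t\}}$.

\begin{lemma}
\label{lemma:Phillips}
For each directed set $\Lambda$, the set $\Gamma$ and the map $\Gamma\to\Lambda$ can be chosen so that the following
holds. Given $T_1,\dots,T_m\in\cB(\ell^\infty(\Gamma),Z)$, $\eps>0$ and $\lambda_0\in\Lambda$, there exists
$t\in\Gamma$ such that $\lambda(t)\ge\lambda_0$ and $|(T_j1_t)_t|<\eps$ for all $j$.
\end{lemma}
\begin{proof}
Let $J_1=\Lambda$, and for $k\ge2$ let $J_k$ be the set of all maps $J_1\times\dots\times J_{k-1}\to\Lambda$.
Let $\Gamma$ be the disjoint union of the sets $\Gamma_n=J_1\times\dots\times J_n$.
For $t=(t_1,\dots,t_n)\in\Gamma_n$, let $\lambda(t)$ be an upper bound of the $n$ elements
\[
t_1,\quad t_2(t_1),\quad\dots,\quad t_n(t_1,\dots,t_{n-1})
\]
of $\Lambda$.

Choose $n$ such that $\|T_j\|/n<\eps/2$ for all $j$. A {\em line in direction $k$} is a subset of $\Gamma_n$
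obtained by fixing all coordinates except the $k$th one. For each line $E$, choose $\beta(E)\ge\lambda_0$
such that $|(T_j1_E)_t|<\eps/2$ for all $j$ whenever $\lambda(t)\ge\beta(E)$.
We now define $t_n,t_{n-1},\dots,t_1$, in this order, by
\[
t_k(s_1,\dots,s_{k-1})=\beta\bigl(\{(s_1,\dots,s_{k-1})\}\times J_k\times\{(t_{k+1},\dots,t_n)\}\bigr).
\]
Let $E_k$ be the line through $t=(t_1,\dots,t_n)$ in direction $k$. Then
\[
\lambda(t)\ge t_k(t_1,\dots,t_{k-1})=\beta(E_k)\ge\lambda_0\qquad(k=1,\dots,n).
\]
Any two of these lines meet only at $t$, so $\|1_t-\frac1n\sum_k1_{E_k}\|_\infty\le1/n$.
Therefore $|(T_j1_t)_t|<\eps/2+\|T_j\|/n<\eps$.
\end{proof}

In what follows, products of tensors are taken in the commutative algebra $A\Ptens A$.
Note that $\Omega^1A$, $A\Ptens R$ and $R\Ptens A$ are closed ideals of this algebra.

\begin{lemma}
\label{lemma:w}
Let $R$ be a maximal ideal of a commutative Banach algebra $A$. Suppose that $R$ is projective and has a
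bounded approximate identity. Then there is a bounded net $(w_\alpha)$ in $\Omega^1A$ such that, for each
$a\in R$, the nets $(a\otimes1)w_\alpha$ and $(1\otimes a)w_\alpha$ converge in norm, and
\begin{equation}
\label{theta}
\lim_\alpha(a\otimes1)w_\alpha=a\otimes1+\theta_a\quad\text{for some }\theta_a\in A\Ptens R.
\end{equation}
\end{lemma}
\begin{proof}
Let $\rho\colon R\to A\Ptens R$ be a morphism which is right inverse to the action, and let
$\rho'\colon R\to R\Ptens A$ be its composition with the flip. Thus, for $a\in R$ and $b\in A$,
\[
\mu\rho(a)=\mu\rho'(a)=a,\qquad(b\otimes1)\rho(a)=\rho(ba),\qquad(1\otimes b)\rho'(a)=\rho'(ba).
\]
If $(e_\alpha)$ is a bounded approximate identity of $R$, then so is $e'_\alpha=2e_\alpha-e_\alpha^3$. Put
\[
w_\alpha=1\otimes1-(1-e_\alpha^2)\otimes(1-e_\alpha^2)-\rho(e_\alpha)\rho'(e'_\alpha).
\]
This net is bounded, and $\mu(w_\alpha)=0$. For $x\in A$ and $y\in R$, the net
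$(x\otimes y)\rho'(e'_\alpha)=(x\otimes1)\rho'(ye'_\alpha)$ converges. By boundedness,
$z\rho'(e'_\alpha)$ converges for each $z\in A\Ptens R$, and the limit lies in $A\Ptens R$.
For $a\in R$ we have $a(1-e_\alpha^2)\to0$ and
$(a\otimes1)\rho(e_\alpha)=\rho(ae_\alpha)\to\rho(a)\in A\Ptens R$. This proves \eqref{theta}.
The convergence of $(1\otimes a)w_\alpha$ follows in the same way, with the two factors interchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ideal}]
Assume that such a net $(z_\lambda)_{\lambda\in\Lambda}$ exists. We will show that $R$ has an identity $r$.
This is a contradiction, because then $z_\lambda=rz_\lambda\to0$.

Replacing $\Lambda$ by $\Lambda\times\N$, we may assume that $\Lambda$ has no greatest element. Take $\Gamma$ and
$Z$ from Lemma~\ref{lemma:Phillips}; then $Z$ contains all finitely supported functions.
For $t\in\Gamma$, put $z_t=z_{\lambda(t)}$, and choose $\varphi_t\in A^*$ with
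$\|\varphi_t\|=\varphi_t(z_t)=1$. Let $\psi$ be the character with kernel $R$, and write
$a^\circ=a-\psi(a)1$ for $a\in A$. Then
\begin{equation}
\label{circ}
(ab)^\circ=ab^\circ+\psi(b)a^\circ=a^\circ b+\psi(a)b^\circ.
\end{equation}

{\em Step 1: a cocycle.} Consider the left Banach $A$-modules
\[
X=\bigl\{x\in\ell^\infty(\Gamma,A):(\|ax_t\|)_t\in Z\text{ for all }a\in R\bigr\},\qquad Y=R\Ptens Z,
\]
where $A$ acts on $X$ coordinatewise and on $Y$ through the first factor. By \eqref{circ}, the formula
\[
F(a,b)(x)=a^\circ\otimes\bigl(\varphi_t(b^\circ x_t)\bigr)_t
\]
defines a bounded $2$-cocycle on $A$ with values in $\cB(X,Y)$. By \eqref{H2}, there is a bounded bilinear
map $G\colon A\times X\to Y$ such that
\[
F(a,b)(x)=aG(b,x)-G(ab,x)+G(a,bx).
\]
Let $\ev_t\in Z^*$ be the evaluation at $t$. Define $G_t\colon A\times A\to R$ by
$G_t(a,z)=(1\otimes\ev_t)G(a,z1_t)$. Then $\|G_t\|\le\|G\|$, and
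\begin{equation}
\label{Gt}
\varphi_t(b^\circ z)\,a^\circ=aG_t(b,z)-G_t(ab,z)+G_t(a,bz)\qquad(a,b,z\in A).
\end{equation}
For $a\in R$ and $f\in R^*$, the formula $T\xi=(f\otimes1)G\bigl(a,(\xi_tz_t)_t\bigr)$ defines a bounded operator
$T\colon\ell^\infty(\Gamma)\to Z$, and $(T1_t)_t=f(G_t(a,z_t))$. So Lemma~\ref{lemma:Phillips} provides a net
$\mathfrak t$ of points $t\in\Gamma$ along which
\begin{equation}
\label{net}
\|az_t\|\to0\quad\text{and}\quad G_t(a,z_t)\to0\ \text{ weakly}\qquad(a\in R).
\end{equation}

{\em Step 2: an approximate identity.} Taking $a\in R$, $b=z_t$ and $z=1$ in \eqref{Gt}, we get
\[
a=aG_t(z_t,1)-G_t(az_t,1)+G_t(a,z_t).
\]
By \eqref{net}, $aG_t(z_t,1)\to a$ weakly along $\mathfrak t$. Passing to convex combinations
\cite[\S11]{BD}, we obtain a bounded approximate identity of $R$. Since $\dg A\le1$, the ideal $R$ is
projective. Thus we may take a net $(w_\alpha)$ as in Lemma~\ref{lemma:w}.

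{\em Step 3: a second approximate identity.} Define operators
\[
\sigma_t\colon A\Ptens A\to R,\qquad\sigma_t(a\otimes z)=\varphi_t(z)a^\circ-G_t(a,z).
\]
Their norms are at most $C=2+\|G\|$. It follows from \eqref{circ} and \eqref{Gt} that
$\sigma_t(ab\otimes z)=a\sigma_t(b\otimes z)+\sigma_t(a\otimes bz)$. Hence
\[
\sigma_t((a\otimes1)w)=a\sigma_t(w)\qquad(a\in A,\ w\in\Omega^1A).
\]
Put
\[
r_t=\lim_\alpha\sigma_t\bigl((1\otimes z_t)w_\alpha\bigr)\in R.
\]
The family $(r_t)$ is bounded, and for $a\in R$ we see from \eqref{theta} that
\[
ar_t=\sigma_t\bigl((1\otimes z_t)(a\otimes1+\theta_a)\bigr)
=a-G_t(a,z_t)+\sigma_t\bigl((1\otimes z_t)\theta_a\bigr).
\]
Since $\theta_a\in A\Ptens R$, we have $\|(1\otimes z_t)\theta_a\|\to0$ along $\mathfrak t$. Therefore
\begin{equation}
\label{weak_ai}
ar_t\to a\ \text{ weakly along }\mathfrak t\qquad(a\in R).
\end{equation}

{\em Step 4: weak compactness.} We claim that $\{r_t:t\in\Gamma\}$ is relatively weakly compact. By Grothendieck's
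double limit criterion \cite{Groth}, it suffices to show that
\begin{equation}
\label{double}
\lim_m\lim_nf_m(r_{t_n})=\lim_n\lim_mf_m(r_{t_n})
\end{equation}
for all sequences $(t_n)$ in $\Gamma$ and $(f_m)$ in the unit ball of $R^*$ for which both sides exist.
This is obvious if $(t_n)$ has a constant subsequence, so we may assume that the $t_n$ are distinct.

For a $k\times k$ matrix $M$, let $\|M\|_{\mathrm h}$ be the infimum of $\max_m\|\xi_m\|\cdot\max_n\|\eta_n\|$
over all representations $M_{mn}=\la\xi_m,\eta_n\ra$ by vectors of a Hilbert space. This is the usual Hilbert
space factorization norm. For $y\in R\Ptens Z$ and any signs $\eps_n$, the matrix
$\bigl(\eps_n(f_m\otimes\ev_{t_n})(y)\bigr)_{m,n\le k}$ has norm at most $\|y\|$, as is clear for elementary tensors.
Now let $a,z\in A$. Averaging over independent signs $\eps_1,\dots,\eps_k$, we have, for $m,n\le k$,
\[
f_m\bigl(G_{t_n}(a,zz_{t_n})\bigr)
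=\EE\,\eps_n(f_m\otimes\ev_{t_n})\,G\Bigl(a,\sum_{j=1}^k\eps_jzz_{t_j}1_{t_j}\Bigr).
\]
The sum on the right has norm at most $\|z\|$ in $X$. So this matrix has norm at most $\|G\|\|a\|\|z\|$.
Also, the matrix $\bigl(f_m(a^\circ)\varphi_{t_n}(zz_{t_n})\bigr)$ has norm at most $2\|a\|\|z\|$. Consequently,
\[
\Bigl\|\Bigl(f_m\bigl(\sigma_{t_n}((1\otimes z_{t_n})w)\bigr)\Bigr)_{m,n\le k}\Bigr\|_{\mathrm h}\le C\|w\|
\]
for $w=a\otimes z$, and hence for all $w\in A\Ptens A$. Taking $w=w_\alpha$ and passing to the limit, we see that the
norms of the matrices $(f_m(r_{t_n}))_{m,n\le k}$ are bounded independently of $k$. By taking an ultraproduct
of the corresponding Hilbert spaces, we obtain bounded sequences $(\xi_m)$ and $(\eta_n)$ in a single Hilbert space
with $f_m(r_{t_n})=\la\xi_m,\eta_n\ra$ for all $m,n$. If $\xi$ and $\eta$ are weak cluster points of these sequences,
then both sides of \eqref{double} equal $\la\xi,\eta\ra$. This proves the claim.

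Thus $(r_t)$ has a weak cluster point $r\in R$ along $\mathfrak t$. By \eqref{weak_ai}, $ar=a$ for all $a\in R$,
as required.
\end{proof}

\section{The main results}

\begin{theorem}
\label{thm:simple}
The Banach algebra $\cA$ is infinite-dimensional, separable, simple and amenable, and it has the metric
approximation property. Moreover,
\[
\dg\cA=\db\cA=1.
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:MAP} and Corollary~\ref{cor:simple}, $\cA$ has the metric approximation property and is simple.
Each of the elements $u_i$ and $v_i/2$ belongs to $\cL_n$ for all large $n$. So Lemmas~\ref{lemma:comm}
and~\ref{lemma:para} show that $(\Delta_n)$ satisfies the conditions of Proposition~\ref{prop:crit}.
Hence $\cA$ is amenable, and $\dg\cA\le\db\cA\le1$.

It remains to show that $\dg\cA\ne0$; we recall the standard argument. Let $X$ be the quotient of $\cA$ by a maximal
left ideal. If $X$ were projective, there would be a nonzero morphism $X\to\cA\Ptens X$. By the approximation
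property, its composition with some $1\otimes f$ $(f\in X^*)$ would be a nonzero morphism $X\to\cA$.
Thus $\cA$ would have a minimal left ideal. Being simple and unital, it would then have finite length as a left
module. This is impossible, because the module endomorphism $x\mapsto xu_i$ is injective (as $u_iv_i=1$) but
not surjective (as $v_iu_i\ne1$).
\end{proof}

\begin{corollary}
There is an infinite-dimensional semisimple Banach algebra $A$ with the metric approximation property which is
quasi-free, i.e., satisfies $H^n(A,M)=0$ for all $n\ge2$ and all Banach $A$-bimodules $M$.
\end{corollary}

\begin{remark}
\label{rem:epi}
Unlike the embeddings considered in \cite{Pir}, the embedding $\cC\to\cA$ does not satisfy the derivation extension
condition (ii) of \cite[Theorem~5.1]{Pir}, by which homological epimorphisms are recognized there. That condition would imply
that $\partial$ extends to a bounded derivation of $\cA$, whereas $\partial$ has arbitrarily large eigenvalues.
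The same applies to every Banach completion of $\cC$.
\end{remark}

For the second main result we use a theorem of \.Zelazko \cite{Zel}: if $\psi$ belongs to the Shilov boundary of a
commutative Banach algebra $A$, then there is a net $(y_\lambda)$ of unit vectors in $A$ such that $ay_\lambda\to0$
for all $a\in\Ker\psi$.

\begin{theorem}
\label{thm:comm}
Let $A$ be a commutative Banach algebra with $\dg A\le1$. Then $A$ is isomorphic to $\CC^n$ for some $n$.
\end{theorem}
\begin{proof}
Let $\psi$ belong to the Shilov boundary of $A$, and let $R=\Ker\psi$. By Theorem~\ref{thm:ideal}, there are
$a_1,\dots,a_k\in R$ and $c>0$ such that
\begin{equation}
\label{below}
\sum_{j=1}^k\|a_jz\|\ge c\|z\|\qquad(z\in R).
\end{equation}
Indeed, otherwise we would obtain a forbidden net, indexed by the pairs consisting of a finite subset of $R$ and a positive number.
Take $(y_\lambda)$ as in \.Zelazko's theorem. Passing to a subnet, we may assume that $\psi(y_\lambda)$ converges.
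Then $a_j(y_\lambda-\psi(y_\lambda)1)$ converges for each $j$, and \eqref{below} shows that
$y_\lambda-\psi(y_\lambda)1$ is a Cauchy net. Hence $(y_\lambda)$ converges to a unit vector $y$ with $Ry=0$.
By \eqref{below}, $y\notin R$. The element $p_\psi=y/\psi(y)$ satisfies
\[
\psi(p_\psi)=1,\qquad ap_\psi=\psi(a)p_\psi\quad(a\in A).
\]
Thus $p_\psi$ is an idempotent whose Gelfand transform is the indicator function of $\{\psi\}$, and the idempotents
corresponding to different points are orthogonal.

It follows that the Shilov boundary is discrete. Being compact, it is finite. The idempotent $1-\sum_\psi p_\psi$
vanishes on the Shilov boundary, so its spectral radius is zero, and it is itself zero. Therefore
$a=\sum_\psi\psi(a)p_\psi$ for all $a\in A$, which completes the proof.
\end{proof}

The dimensions of a nonunital Banach algebra are, by definition, those of its unitization. Since
$\dg\CC^n=\db\CC^n=0$, we obtain the following form of the global dimension theorem.

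\begin{corollary}
Let $A$ be a nonzero commutative Banach algebra, unital or not. Then either $A\cong\CC^n$ and $\dg A=\db A=0$, or
$2\le\dg A\le\db A$. In particular, the second alternative holds if $A$ is infinite-dimensional or radical.
\end{corollary}

\end{document}
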